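\documentclass[leqno]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Nn}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1}:}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Global water waves with crests]{Global solutions of the 2D water wave equation with angled crests and cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

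\begin{abstract}
We study the 2D water wave equation for a bounded body of fluid whose interface has corners or cusps. Such solutions have been constructed for short times, and some are known to break down. We prove global existence under a pointwise, scale invariant condition on the data which allows cusps and corners of every angle less than $\pi/2$. We also describe the crest for all time. Its tip is in free fall. If the velocity gradient vanishes at the tip, the crest is rigid forever. If the gradient has a finite nonzero limit, the crest closes as $t\to\infty$. If the gradient is infinite, the corner turns into a cusp instantly.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the long time behavior of water waves with a singular interface. The fluid is inviscid, incompressible and irrotational, has density one, and occupies a bounded domain $\Om(t)\subset\C$. There is no surface tension and gravity is $-i$. The velocity $v$ and the pressure $p$ satisfy
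\begin{equation}\label{euler}
\begin{cases}
v_t+(v\cdot\nabla)v=-\nabla p-i,\qquad \operatorname{div}v=\operatorname{curl}v=0&\text{in }\Om(t),\\
p=0&\text{on }\p\Om(t),\\
\p\Om(t)\text{ moves with the fluid.}
\end{cases}
\end{equation}
Passing to a freely falling frame removes the term $-i$, and we always work in that frame.

For smooth interfaces, local well-posedness for large data goes back to Wu \cite{Wu97}; see \cite{IPTT} for bounded domains and further references. Small localized waves on deep water are global \cite{IP,AD,IT}, while large ones can self-intersect \cite{CCFGG}.

Kinsey and Wu \cite{KW} and Wu \cite{Wu19} developed a local theory that allows acute corners and cusps. Agrawal \cite{Ag20} proved that these singularities are rigid: as long as the solution lasts, the tip falls freely and the tangents at the tip do not move. C\'ordoba, Enciso and Grubic \cite{CEG1,CEG2} constructed local solutions whose angle does change. For bounded domains, there are crested solutions that break down in finite time \cite{Ag23,CEG2}. It is natural to ask whether a crest, and in particular a rigid one, can last forever. To our knowledge, the only crests known to do so belong to special solutions in unbounded domains: the extreme Stokes waves \cite{AFT}, the wedge flows of Longuet-Higgins \cite{LH80}, and self-similar flows \cite{Wu12}.

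We answer this question for a class of data defined by inequalities, with no symmetry assumption. Roughly, the fluid is being stretched, and the strain varies slowly on the scale of the local width of the domain. We prove the following.
\begin{enumerate}
\item The solution exists for all $t\ge0$. The interface never intersects itself and no new singularity forms.
\item The crests remain singular and their tips are in free fall. Every particle has a limiting velocity.
\item A crest at which $\nabla v$ vanishes is rigid for all time. Every angle in $[0,\pi/2)$ occurs.
\item A crest at which $|\nabla v|$ has a finite nonzero limit closes as $t\to\infty$. If the limit is infinite, the crest is a cusp for every $t>0$.
\end{enumerate}

The mechanism is stretching rather than dispersion. The local models are the flows with linear velocity found by Dirichlet and Longuet-Higgins \cite{LH72}; see \cite{LP,RSS} for accounts of these, and \cite{Pu} for a linearized analysis of the ellipse. Expansion is known to stabilize affine motions of a compressible gas \cite{HJ,SS}. Near a crest there are two further difficulties. The Taylor coefficient vanishes, and infinitely many length scales evolve at different speeds. In a rigid crest these speeds tend to zero, so there is no decay that is uniform in space. We therefore give each particle its own length scale and its own clock. Our top order energy is a localized form of the one of Christodoulou and Lindblad \cite{CL}. The lower order terms are controlled by compactness and a Liouville theorem, in the manner of Simon \cite{Si}.

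We fix notation and give a heuristic explanation in \S\ref{s:prelim}. The results are stated in \S\ref{s:main} and proved in \S\ref{s:proofs}. Explicit initial data are given in \S\ref{s:ex}.

\section{Notation and preliminaries}\label{s:prelim}

Write $z=x+iy$ and $D_t=\p_t+v\cdot\nabla$. The function $\bar v$ is holomorphic. Set
\[
\G=\p_z\bar v,\qquad q=D_tp .
\]
The matrix $\nabla v$ is symmetric with eigenvalues $\pm|\G|$. Where $\G\ne0$ we define
\[
m=\frac{2p_{zz}}{\G|\G|},\qquad \sigma=-4|\G|\Re m,\qquad h=\Big(\frac p{|\G|^2}+\frac{|\nabla p|^2}{4|\G|^4}\Big)^{1/2},
\]
\[
\Nn_k=\sum_{j=2}^k\frac{h^{j-1}|\nabla^jv|}{|\G|}+\sum_{j=3}^k\frac{h^{j-2}|\nabla^jp|}{|\G|^2}.
\]
The function $h$ is a length, which plays the role of the local width. The quantities $m$ and $\Nn_k$ are invariant under translations, rotations, Galilean transformations, and independent rescalings of space and time.

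From $D_t\bar v=-2p_z$ and $\p_zD_t=D_t\p_z+\G\p_{\bar z}$ we get
\begin{equation}\label{id}
\begin{gathered}
\Delta p=-2|\G|^2,\qquad D_t\G=-m\G|\G|,\qquad \Delta q=16\Re(\bar\G p_{zz})=\sigma\Delta p,\\
D_tp_z=q_z-\G p_{\bar z},\qquad D_tp_{zz}=q_{zz}+\G|\G|^2-\G_zp_{\bar z}.
\end{gathered}
\end{equation}
We also note that
\begin{equation}\label{hess}
p_{yy}=-|\G|^2-|\G|\Re(m\G),\qquad \det\nabla^2p=|\G|^4(1-|m|^2).
\end{equation}
Both $p$ and $q$ vanish on $\p\Om$. By the maximum principle and Hopf's lemma, $p>0$ in $\Om$ and $\nabla p\ne0$ at smooth boundary points. The Taylor coefficient is $|\nabla p|=2|\G|^2h$.

\medskip\noindent\textbf{Existence of smooth solutions}\medskip

We use the following consequence of the well-posedness theorem and the continuation criterion of Ifrim, Pineau, Tataru and Taylor.

\begin{thm}[\cite{IPTT}]\label{t:lwp}
Smooth data on a smooth bounded connected domain, with positive Taylor coefficient, generate a unique smooth solution of \eqref{euler}. It continues past a finite time $T$ if the following hold uniformly on $[0,T)$: the Taylor coefficient is bounded below, the boundary stays away from self-intersection, $v$ is bounded in $W^{1,\infty}$, and the boundary is bounded in $C^{1,1/2}$.
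\end{thm}

We also use two standard elliptic facts. On a bounded $C^2$ domain $U$,
\begin{equation}\label{jk}
\|F\|_{H^{1/2}(U)}\le C\big(\|F\|_{L^2(\p U)}+\|\Delta F\|_{H^{-1}(U)}\big),
\end{equation}
see \cite{JK}. Next, suppose $F$ vanishes on a piece of boundary that is flattened by an $H^{10}$ diffeomorphism. Then the $H^{10}$ norm of $F$ near that piece is bounded by $\|\Delta F\|_{H^8}+\|F\|_{L^2}$, taken on a larger neighborhood.

\medskip\noindent\textbf{Heuristics}\medskip

If $\Nn_3\equiv0$, then $v$ is affine, $p$ is quadratic and $q=\sigma p$. In the time variable $\tau=\int|\G|\,dt$, \eqref{id} reduces to
\[
\frac{dm}{d\tau}=2+m^2-3m\Re m .
\]
A wedge of angle $\Theta<\pi/2$, stretched along its bisector, has $m=1/\cos\Theta$. Its equations of motion are those found at a corner in \cite{CEG2}. The fixed point $m=1$ attracts all of $[1,\infty)$, and it corresponds to a stretching strip or parabola with $|\G|=1/t$.

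A stretching strip has length of order $t$ and width of order $1/t$. A disturbance carried by the flow therefore has a wavelength that grows like $t^2$ relative to the width. So we expect $\Nn_k$ to decay along each particle path once $\tau$ is large. If $\G$ vanishes at a crest, then $\tau$ vanishes there for all time. The crest then keeps its angle, while the part of the fluid that still resembles the initial wedge shrinks toward the tip.

\section{Main results}\label{s:main}

\begin{defn}\label{d:drop}
A \emph{drop} consists of a bounded connected open set $\Om$, a finite, possibly empty, set $S\subset\p\Om$ of \emph{crests}, and functions $v,p\in C(\Ob)\cap C^\infty(\Ob\setminus S)$ such that:
\begin{enumerate}
\item $\Om$ is a smooth domain near each point of $\p\Om\setminus S$;
\item $\bar v$ is holomorphic, $\Delta p=-2|\G|^2$ in $\Om$, and $p=0$ on $\p\Om$;
\item $\G\ne0$ on $\Ob\setminus S$, and $(1+|\G|^2)h\to0$ at $S$.
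\end{enumerate}
The drop is \emph{$(M,\ep)$-admissible} if
\[
\Re\G\ge0\quad\text{and}\quad\dist(m,[1,M])+\Nn_{10}\le\ep\qquad\text{on }\Ob\setminus S .
\]
\end{defn}

The velocity need not be small, and $|\G|$ may tend to $0$ or to $\infty$ at a crest. The sign condition on $\G$ is used only to exclude self-intersection. From now on, implicit constants depend only on $M$ unless we say otherwise, and a subscript $0$ denotes initial values.

\begin{thm}\label{t:global}
For every $M\ge1$ there is $\ep_0>0$ such that every $(M,\ep)$-admissible drop with $0<\ep\le\ep_0$ generates a solution of \eqref{euler} for all $t\ge0$, in the following sense.

There is a continuous map $\Phi:\Ob_0\times[0,\infty)\to\C$ with $\Phi(a,0)=a$. Each $\Phi(\cdot,t)$ is injective, and is an area preserving $C^7$ diffeomorphism on $\Ob_0\setminus S$. On the closure of $\Om(t)=\Phi(\Om_0,t)$ there are continuous functions $v,p$, of class $C^7$ off $\Phi(S,t)$, such that $\bar v$ is holomorphic, $p=0$ on $\p\Om(t)$, and
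\[
\Phi_t=v\circ\Phi,\qquad\Phi_{tt}=-\nabla p\circ\Phi .
\]
Moreover:
\begin{enumerate}
\item $\Om(t)=\{x_-(t)<x<x_+(t),\ y_-(x,t)<y<y_+(x,t)\}$ is a Jordan domain. Crests can occur only at its two ends.
\item Let $a\notin S$ and $\theta=1+t|\G_0(a)|$. At the point $\Phi(a,t)$,
\[
|\G|\le|\G_0|,\qquad|\G|\approx|\G_0|\theta^{-1},\qquad h_0\theta^{-3}\lesssim h\lesssim h_0\theta^{-1},
\]
\[
|m-1|\lesssim\theta^{-1/2},\qquad\Nn_7\lesssim\ep^{1/2}\theta^{-1/2}.
\]
\item There is $V\in C(\Ob_0)$ such that
\[
|\Phi_t(a,t)-V(a)|\lesssim|\G_0|h_0\theta^{-2},\qquad|\Phi(a,t)-a-tV(a)|\lesssim h_0 .
\]
\end{enumerate}
\end{thm}

The next theorem describes the singularities of this solution.

\begin{thm}\label{t:crest}
Let $a_*\in S$ and $z_*(t)=x_*(t)+iy_*(t)=\Phi(a_*,t)$. For all $t\ge0$ we have $z_*(t)=a_*+tv_0(a_*)$ and $\nabla p\to0$ at $z_*(t)$, and no open disc contained in $\Om(t)$ has $z_*(t)$ on its boundary. Suppose in addition that $|\G_0(a)|\to\gamma\in[0,\infty]$ as $a\to a_*$.
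\begin{enumerate}
\item If $\gamma=0$, then for all $t\ge0$ we have $\nabla v\to0$ at $z_*(t)$ and $\nabla\Phi(a,t)\to I$ as $a\to a_*$. If the initial interface has one-sided unit tangents at $a_*$, then the interface at time $t$ has the same one-sided unit tangents at $z_*(t)$.
\item If $\gamma>0$, then for all $t>0$
\[
\limsup_{x\to x_*(t)}\frac{y_+(x,t)-y_-(x,t)}{|x-x_*(t)|}\lesssim(1+\gamma t)^{-1/4}.
\]
For $\gamma=\infty$ the left side is zero, and we then say that the crest is a cusp.
\end{enumerate}
\end{thm}

\begin{cor}\label{c:angles}
Let $0\le\Theta<\pi/2$.
\begin{enumerate}
\item There is a global solution of finite energy whose interface is $C^7$ except at one point, where it has a crest of angle $\Theta$ for all $t\ge0$. The crest neither opens nor tilts.
\item If $\Theta>0$, there is also a global solution whose crest has angle $\Theta$ at $t=0$ and is a cusp for all $t>0$, with $\|\nabla v(t)\|_\infty\approx1/t$.
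\end{enumerate}
\end{cor}

Run backwards, the second solution blows up in finite time, and its cusp opens into a corner at the blow up time.

\begin{rmk}
We do not prove uniqueness when $S\ne\emptyset$. Also, our rigid examples do not lie in the energy class of \cite{KW,Wu19,Ag23}. For a corner of angle $\Theta$ with $|\G|\approx|z|^\beta$, that class requires $(1+\beta)\Theta>\pi/2$, while our examples satisfy the opposite inequality. We do not know whether that class contains global solutions with a crest.
\end{rmk}

\section{Proofs}\label{s:proofs}

We first give the criterion that excludes self-intersection.

\begin{lem}\label{l:inj}
Let $\Om$ and $S$ be as in Definition \ref{d:drop}. Let $\Phi:\Ob\to\C$ be continuous, and a local $C^2$ diffeomorphism off $S$. Let $p\in C(\Ob)\cap C^2(\Ob\setminus S)$ be positive in $\Om$ and zero on $\p\Om$. Use $x+iy=\Phi$ as local coordinates, and assume that $p_{yy}<0$ on $\Ob\setminus S$, $\nabla p\neq0$ on $\p\Om\setminus S$, and $\nabla p\to0$ at $S$. Then $\Phi$ is injective, and $\Phi(\Om)$ has the form stated in Theorem \ref{t:global}(1).
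\end{lem}

\begin{proof}
Through each point of $\Om$ passes a maximal curve on which $x$ is constant. Call it a chord. Along a chord, $y$ is monotone and bounded, and $p$ is a positive, strictly concave function of $y$ that tends to $0$ at both ends. Hence $|p_y|$ is bounded below near the ends. So the chord does not accumulate at $S$, and it meets $\p\Om\setminus S$ transversally at both ends.

Each chord contains exactly one point of $K=\Om\cap\{p_y=0\}$, and this point depends continuously on the chord. Thus $K$ is a connected $1$-manifold, and $x$ is a local coordinate on it. It follows that $x$ maps $K$ bijectively onto an interval $(x_-,x_+)$. Therefore $\Phi$ is injective on the union of the closed chords.

The remaining points of $\Ob$ are the crests and the boundary points with $p_y=0$. The latter are isolated in $\p\Om\setminus S$ because $p_{yy}\ne0$, so only countably many points remain. The closed chords over a compact subinterval form a compact set, so every remaining point has $x=x_\pm$. The set $\{x=x_+\}$ is the intersection of the nested compact connected sets $\overline{\Om\cap\{x>x_+-1/k\}}$. Being connected and countable, it is a single point. The same holds for $x_-$.
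\end{proof}

\noindent\textbf{The a priori estimate}\medskip

We now consider smooth solutions and prove estimates that depend only on $M$. Let $\delta>0$ be small and put $\Lambda=(\log\frac1\delta)^{1/2}$. Define the local clock $\tau$ and a weight $\omega$ by
\[
D_t\tau=|\G|,\quad\tau|_{t=0}=0,\qquad\frac{d}{d\tau}\log\omega=\max(\Lambda-\tau,-\tfrac12),\quad\omega(0)=1 .
\]
Then $\log\omega$ is concave, and $e^{-\tau/2}\le\omega(\tau)\le\delta^{-1}e^{-\tau/2}$. Let $d$ be the intrinsic distance on $\Ob(t)$ for the metric $|dz|/h$, and let $B_R(z)$ be its balls. Put
\begin{multline*}
X(z,t)=\Nn_8(z,t)+\bigg(\int_{\Om}(1-d(z,\cdot))_+\,\Nn_{10}^2\,\frac{dA}{h^2}\\
+\int_{\p\Om}(1-d(z,\cdot))_+\frac{h^{16}|\nabla^{10}p|^2}{|\G|^4}\,\frac{ds}h\bigg)^{1/2}.
\end{multline*}
This is a continuous, scale invariant function. Our \emph{standing hypotheses} are that the solution is smooth on $[0,t_*]$ with $\G\ne0$, that $\dist(m,[1,M])+\Nn_{10}\le\delta^4$ at $t=0$, and that on $[0,t_*]$
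\begin{equation}\label{boot}
X\le\delta^3\omega(\tau),\qquad\dist(m,[1,M])\le\tfrac14,\qquad h|\nabla\tau|+h^2|\nabla^2\tau|\le\delta .
\end{equation}

These give uniform local geometry. We have $|\nabla p|\le2|\G|^2h$, $|\nabla^2p|\lesssim|\G|^2$ and $|\nabla\G|\lesssim|\G|/h$, hence $|\nabla h|\lesssim1$. So $h$, $|\G|$ and $\omega(\tau)$ vary by at most a factor $e^{CR}$ on $B_R(z_0)$.

Choose units in which $|\G(z_0)|=h(z_0)=1$. On $B_R(z_0)$, $p$ is bounded in $C^8$, and $|\nabla p|$ is bounded below on the boundary. Thus $B_R(z_0)$ is covered by a bounded number of charts of size bounded below, each a disc or a region under a graph with bounded $C^8$ norm. These bounds depend on $R$. Sobolev norms on $B_R$ are computed in these charts. In particular $X\lesssim\delta^4$ at $t=0$.

\begin{lem}\label{l:ell}
Under the standing hypotheses, with $\delta$ small,
\begin{equation}\label{barrier}
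|q-\sigma p|\lesssim\delta^3\omega(\tau)|\G|p .
\end{equation}
Let $v_{z_0}$ and $p_{z_0}$ be the Taylor polynomials of $v$ and $p$ at $z_0$, of degrees one and two. In units where $|\G(z_0)|=h(z_0)=1$, we have on $B_R(z_0)$
\begin{multline}\label{ell}
\|v-v_{z_0}\|_{H^{10}}+\|p-p_{z_0}\|_{H^{21/2}}+\|\nabla^{10}p\|_{L^2(\p\Om)}\\
+\|q-\sigma(z_0)p\|_{H^{10}}\le C_R\,\delta^3\omega(\tau(z_0)).
\end{multline}
\end{lem}

\begin{proof}
The function $r=q-\sigma p$ vanishes on $\p\Om$. By \eqref{id} and $\sigma=-8\Re(p_{zz}/\G)$,
\[
|\Delta r|=|2\nabla\sigma\cdot\nabla p+p\Delta\sigma|\lesssim\delta^3\omega|\G|^3 .
\]
The function $\omega(\tau)|\G|p$ is $C^{1,1}$, and by \eqref{boot}
\[
-\Delta(\omega|\G|p)\ge(2-C\Lambda^2\delta)\,\omega|\G|^3\ge\omega|\G|^3 .
\]
The maximum principle gives \eqref{barrier}.

The bounds on $v-v_{z_0}$ and $p-p_{z_0}$ in $H^{10}$, and on the boundary term, follow from \eqref{boot}. Now $\Delta\nabla^{10}p=-2\nabla^{10}|\G|^2$, and $\nabla^9|\G|^2$ is $O(\delta^3\omega)$ in $L^2$. Applying \eqref{jk} to cutoffs of $\nabla^{10}p$ gives the extra half derivative.

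Finally let $r_0=q-\sigma(z_0)p$. It vanishes on $\p\Om$ and is $O(\delta^3\omega)$ by \eqref{barrier}. Its Laplacian $16\Re(\bar\G p_{zz})+2\sigma(z_0)|\G|^2$ vanishes at $z_0$, so it is $O(\delta^3\omega)$ in $H^8$. We flatten the boundary by using $p$ as one coordinate, which is an $H^{10}$ change of variables with bounded norm. Elliptic regularity then bounds $r_0$ in $H^{10}$.
\end{proof}

\begin{lem}\label{l:ode}
Under the standing hypotheses, with $\delta$ small,
\begin{gather}
|\Im m|\lesssim\delta^2e^{-\tau/2},\qquad|m-1|\lesssim e^{-\tau/2},\qquad\dist(m,[1,M])\lesssim\delta^2,\label{m}\\
-3-Ce^{-\tau/2}\le|\G|^{-1}D_t\log h\le-1+Ce^{-\tau/2},\label{h}\\
h|\nabla\tau|+h^2|\nabla^2\tau|\lesssim\delta^2 .\label{tau}
\end{gather}
Moreover, if two particles are at $d$-distance $R$ at some time, their $d$-distance at all earlier times is $O(R)$.
\end{lem}

\begin{proof}
Let a prime denote $|\G|^{-1}D_t$, write $m=m_1+im_2$, and put $\mathfrak e=\delta^2e^{-\tau/2}$. By \eqref{ell}, $|\nabla^jq-\sigma\nabla^jp|\lesssim\mathfrak e|\G|^3h^{2-j}$ for $j\le2$. Then \eqref{id} gives $m'=2+m^2-3mm_1+O(\mathfrak e)$, that is,
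\[
m_2'=-m_1m_2+O(\mathfrak e),\qquad(m_1-1)'=-2(m_1+1)(m_1-1)-m_2^2+O(\mathfrak e).
\]
Since $m_1\ge3/4$, integration gives \eqref{m}.

Write $h^2=A+B$ with $A=p|\G|^{-2}$ and $B=|p_z|^2|\G|^{-4}$. By \eqref{id},
\[
A'=-2m_1A+O(\mathfrak eh^2),\qquad|B'+4m_1B|\le2B+O(\mathfrak eh^2).
\]
This proves \eqref{h}. Next,
\[
D_t|\nabla\tau|\le|\G||\nabla\tau|+\big|\nabla|\G|\big|,\qquad
D_t|\nabla^2\tau|\le2|\G||\nabla^2\tau|+C|\nabla^2v||\nabla\tau|+\big|\nabla^2|\G|\big| .
\]
By \eqref{h}, the left side $Y$ of \eqref{tau} satisfies $Y'\le Ce^{-\tau/2}Y+C\mathfrak e$. It vanishes initially, so \eqref{tau} follows.

A material line element satisfies $(\log|dz|)'\ge-1$. Hence $(\log(|dz|/h))'\ge-Ce^{-\tau/2}$, which gives the last statement.
\end{proof}

It remains to improve the bound on $X$. For this we need a Liouville theorem for two model flows, the strip and the parabola. They are defined for $0<t\le1$ by
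\begin{equation}\label{models}
\begin{gathered}
D_t=\p_t+t^{-1}(x\p_x-y\p_y),\qquad|\G|=1/t,\qquad\Om^0(t)=\{p^0>0\},\\
p^0=t^{-2}(t^{-2}-y^2)\qquad\text{or}\qquad p^0=t^{-2}(2\rho t^{-3}x-y^2),\quad0<|\rho|\le1 .
\end{gathered}
\end{equation}

\begin{lem}\label{l:liou}
Let $\phi,f$ be locally Lipschitz on $\{(z,t):z\in\overline{\Om^0(t)},\ 0<t\le1\}$, with $\phi$ harmonic in $z$. Suppose their Taylor polynomials of degree two in $z$ vanish along one particle path. With $h$ the length scale of the model, assume that
\begin{equation}\label{growth}
|\nabla^j\phi|\lesssim t^{-3/2}h^{2-j}\ \ (3\le j\le9),\qquad|\nabla^jf|\lesssim t^{-5/2}h^{2-j}\ \ (3\le j\le8).
\end{equation}
Assume also that $D_t\phi+f=0$, and that
\[
g:=D_tf+\tfrac4tf+\nabla\phi\cdot\nabla p^0-\Pi
\]
vanishes on $\p\Om^0(t)$ for almost every $t$, where $\Pi(\cdot,t)$ is a polynomial of degree at most two. Then $\phi=f=0$.
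\end{lem}

\begin{proof}
\textbf{Step 1}: Let $w=\xi+i\eta$ range over the strip $|\eta|<1$. Put $z=w/t$ in the first model and $z=\frac12\rho t^{-3}(w^2+1)$ in the second. The latter is a branched double cover of $\Om^0(t)$. In both models, direct computation gives
\[
|z_w|+|z_{ww}|\lesssim h\lesssim t^{-3}(1+|\xi|),
\]
and on the lines $\eta=\pm1$ we have $|\nabla p^0|/|z_w|=2/t^2$ and $D_t=L:=\p_t+\frac{2\xi}t\p_\xi$.

Regard $\phi$ and $f$ as functions of $w$, and put $\psi=\p_\xi^5\phi$ and $k=\p_\xi^5f$. Since $z$ is at most quadratic in $w$, we have $\p_\xi^5\Pi=0$. For the same reason, $\psi$ and $k$ involve only $z$-derivatives of order at least three. So \eqref{growth} gives
\begin{equation}\label{poly}
|\nabla\psi|+t|k|\lesssim t^{-15/2}(1+|\xi|)^2 .
\end{equation}
The function $\psi$ is harmonic. With $\nu$ the outer normal, on $\eta=\pm1$ we have
\[
L\psi+\tfrac{10}t\psi=-k,\qquad Lk+\tfrac{14}tk=\tfrac2{t^2}\p_\nu\psi .
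\]

\step{2} Let $\varpi=e^{-c|\xi|}$ with $c>0$ small, and put
\[
I=\int_{|\eta|<1}\varpi|\nabla\psi|^2,\qquad J=\frac{t^2}2\int_{|\eta|=1}\varpi k^2 .
\]
The function $U=L\psi+\frac{10}t\psi$ has polynomial growth, equals $-k$ on the boundary, and satisfies $\Delta U=\frac4t\p_\xi^2\psi$. The Poisson kernel of the strip and the gradient of its Green function are integrable and decay exponentially in $\xi$. By Schur's test, $\int\varpi U^2\lesssim t^{-2}(I+J)$, uniformly for small $c$.

We compute $\int\varpi\nabla\psi\cdot\nabla U$ once from the definition of $U$ and once by Green's formula. Using $\p_\xi(\xi\varpi)\le\varpi$, we get
\[
\tfrac12\dot I+\tfrac9tI\le-\int_{|\eta|=1}\varpi k\,\p_\nu\psi+c\int\varpi|U||\p_\xi\psi| .
\]
The equation for $k$ gives in the same way
\[
\tfrac12\dot J+\tfrac{12}tJ\le\int_{|\eta|=1}\varpi k\,\p_\nu\psi .
\]
For small $c$, adding the two shows that $t^{17}(I+J)$ is nonincreasing. By \eqref{poly} it tends to $0$ as $t\to0$. Hence $\nabla\psi=0$, and $\phi$ is the real part of a polynomial in $w$ of degree at most five.

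\step{3} For the parabola, $\phi$ is even in $w$, so it is a polynomial of degree at most two in $(x,y)$. Hence $\phi=0$ and $f=0$.

For the strip, $\nabla^3\phi$ is a bounded polynomial in $z$ and $\bar z$ whose components are real parts of holomorphic polynomials, so it is constant. Thus
\[
\phi=\alpha(t)(x^3-3xy^2)+\beta(t)(3x^2y-y^3)+\text{terms of lower degree},
\]
and $|\alpha|+|\beta|\lesssim t^{-1/2}$ by \eqref{growth}. Then $f=-D_t\phi$ and $g$ are polynomials of degree at most three. As $g$ vanishes on both boundary lines, it is divisible by $t^{-2}-y^2$. So its coefficients of $x^3$ and $x^2y$ vanish, which means
\[
(\p_t+\tfrac7t)(\p_t+\tfrac3t)\alpha=0,\qquad(\p_t+\tfrac5t)(\p_t+\tfrac1t)\beta+\tfrac2{t^2}\beta=0 .
\]
The solutions are spanned by $t^{-3},t^{-6}$ and by $t^{-2},t^{-3}$ respectively. The bound $t^{-1/2}$ forces $\alpha=\beta=0$. Again $\phi=f=0$.
\end{proof}

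\begin{prop}\label{p:main}
There is $\delta_0(M)>0$ such that, for $\delta\le\delta_0$, the standing hypotheses imply $X\le\frac12\delta^3\omega(\tau)$ at time $t_*$.
\end{prop}

\begin{proof}
Suppose the bound fails for a sequence of solutions with $\delta=\delta_n\to0$. We pass to subsequences freely, and we write $N=10$.

\step{1} \emph{Normalization.} By the symmetries, we may assume that the bound fails at $(z,t)=(0,1)$, and that $v=0$, $\G=1$, $h=1$ there. The initial time becomes some $t_n\le1$. Let $\zeta_n(t)$ be the particle path with $\zeta_n(1)=0$, and let $\G_n,\sigma_n,\tau_n$ be the values of $\G,\sigma,\tau$ along it. Put
\[
\kappa_n=\delta_n^3\,\omega(\tau_n(1)),\qquad b_n(t)=\frac{\omega(\tau_n(t))}{\omega(\tau_n(1))},\qquad\lambda_n=\max(\Lambda_n-\tau_n(1),-\tfrac12).
\]
Then $\kappa_n\to0$ and $X(0,1)>\kappa_n/2$. By the concavity of $\log\omega$,
\begin{equation}\label{b}
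b_n(t)\le\exp\big(-\lambda_n(\tau_n(1)-\tau_n(t))\big).
\end{equation}
Let $v_n,p_n$ be the Taylor polynomials of $v,p$ at $\zeta_n(t)$, of degrees one and two. Define $u,f,g$, which depend on $n$, by
\[
v=v_n+\kappa_nu,\qquad p=p_n+\kappa_nf,\qquad q=\sigma_np+\kappa_ng .
\]

We work on intervals $[t_0,1]$ on which $|\G_n|^{\pm1}$, $h(\zeta_n)^{\pm1}$ and $b_n$ are bounded uniformly in $n$. Constants may depend on these bounds. By Lemma \ref{l:ell}, on $B_R(\zeta_n(t))$,
\begin{equation}\label{bdd}
\|u\|_{H^N}+\|f\|_{H^{N+1/2}}+\|\nabla^Nf\|_{L^2(\p\Om)}+\|g\|_{H^N}\le C_R\,b_n(t).
\end{equation}
Substituting into $D_tv=-\nabla p$ and $D_tp=q$ gives
\begin{equation}\label{lin}
D_tu+(u\cdot\nabla)v_n+\nabla f=0,\qquad D_tf+u\cdot\nabla p_n-\sigma_nf-g=\Pi_n,
\end{equation}
where $\kappa_n\Pi_n=\sigma_np_n-\p_tp_n-v_n\cdot\nabla p_n$ is a quadratic polynomial.

Here we used that $D_t$ preserves the order of vanishing along a particle path. A priori the left side of the first equation is affine. It vanishes with its gradient at $\zeta_n(t)$, so it is zero. For the same reason, $\Pi_n$ is the Taylor polynomial of $u\cdot\nabla p_n-g$. Thus $\Pi_n$, $D_tu$ and $D_tf$ are $O(b_n)$ in $C^7(B_R)$.

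\step{2} \emph{An energy inequality.} Let $T=\nabla^\perp p$, which is tangent to $\p\Om$, and define $\D F=\nabla^NF[T,\dots,T]$. Since $\operatorname{div}v=0$, we have $D_tT=(T\cdot\nabla)v+\nabla^\perp q$. The first of these terms cancels the term of $[D_t,\nabla^N]$ that contains $\nabla v$. This leaves
\begin{equation}\label{comm}
\begin{split}
D_t\D F=\D D_tF&+N\nabla^NF[\nabla^\perp q,T,\dots,T]-\D v\cdot\nabla F\\
&+\sum_{j=2}^{N-1}\nabla^jv*\nabla^{N+1-j}F*T^N,
\end{split}
\end{equation}
where $*$ denotes a contraction with constant coefficients.

Let $D_t\chi=0$ and $\chi(\cdot,1)=\min\{1,(2-d(0,\cdot))_+\}$. By Lemma \ref{l:ode}, $\chi(\cdot,t)$ is supported in $B_{R_0}(\zeta_n(t))$ with $R_0=R_0(M)$. Put
\[
E_n(t)=\int_\Om\chi^2|\D u|^2\,dA+\int_{\p\Om}\chi^2\frac{(\D f)^2}{|\nabla p|}\,ds,
\]
\[
\ell_n(t)=\|u\|_{H^{N-1/4}}+\|f\|_{H^N}+\|g\|_{H^{N-1/4}}+\kappa_n ,
\]
with the norms taken on $B_{R_0}(\zeta_n(t))$. Note that $\ell_n$ controls $u,f,g$ in $C^{N-2}$, and their derivatives of order $N-1$ in $L^2(\p\Om)$. We claim that
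\begin{equation}\label{energy}
\dot E_n\le(2N\sigma_n+2|\G_n|)E_n+C\ell_n .
\end{equation}

First, $g=0$ on $\p\Om$, so $(T\cdot\nabla)^Ng=0$ there. Expanding this expresses $\D g$ as a sum of terms $\nabla^jg$, $1\le j\le N-1$, multiplied by polynomials in the derivatives of $p$ of order at most $N+1-j$. These coefficients are bounded for $j\ge3$, and bounded in $L^2(\p\Om)$ for $j=1,2$. Hence $\|\D g\|_{L^2(\p\Om)}\lesssim\ell_n$.

Now apply \eqref{comm} to $v$ and to $p$, use $\nabla^\perp q=\sigma_nT+\kappa_n\nabla^\perp g$, and divide by $\kappa_n$. Since $\D\nabla f-\nabla\D f$ is bounded by $C|\nabla^Nf|$, we obtain
\begin{align*}
D_t\D u&=N\sigma_n\D u-(\D u\cdot\nabla)v-\nabla\D f+R_1,&\|R_1\|_{L^2(\Om)}&\lesssim\ell_n,\\
D_t\D f&=(N+1)\sigma_n\D f+|\nabla p|\,\nu\cdot\D u+R_2,&\|R_2\|_{L^2(\p\Om)}&\lesssim\ell_n,
\end{align*}
where $\nu$ is the outer normal and the second equation is taken on $\p\Om$. Also
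\[
D_t\frac{ds}{|\nabla p|}=-\frac{\p_\nu q}{\p_\nu p}\,\frac{ds}{|\nabla p|}=-(\sigma_n+O(\kappa_n))\frac{ds}{|\nabla p|}.
\]
Differentiate $E_n$ and integrate $\chi^2\D u\cdot\nabla\D f$ by parts. The two boundary terms containing $\nu\cdot\D u$ cancel. The remaining integral of $\D f\operatorname{div}(\chi^2\D u)$ is $O(\ell_n)$, because $\operatorname{div}u=0$ gives $|\operatorname{div}\D u|\lesssim|\nabla^Nu|$. Since $\sigma_n<0$, \eqref{energy} follows.

In the next two steps we prove that
\begin{equation}\label{goal}
E_n(1)\to0,\qquad u(\cdot,1),\,f(\cdot,1)\to0\ \text{ uniformly on every }B_R(0).
\end{equation}

\step{3} \emph{The case $\lambda_n\to\infty$.} Let $c=1/(2M+2)$ and $t_0=\max(t_n,1-c)$. Since $D_t|\G|^{-1}=\Re m$, we have $1\le|\G_n|\le2$ on $[t_0,1]$. By \eqref{h}, $h(\zeta_n)\approx1$ there, and by \eqref{b}, $b_n\le e^{-\lambda_n(1-t)}$.

At time $t_0$ we have $X/\kappa_n\to0$ uniformly on $B_R(\zeta_n(t_0))$. If $t_0=1-c$, this holds because $b_n(t_0)\to0$. If $t_0=t_n$, it holds because $X\lesssim\delta_n^4$ and $\kappa_n\ge\delta_n^3e^{-\tau_n(1)/2}\gtrsim\delta_n^3$. So $u$, $f$ and $E_n$ tend to zero at time $t_0$.

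Moreover $\int_{t_0}^1b_n\,dt\to0$, and hence $\int_{t_0}^1\ell_n\,dt\to0$. Integrating \eqref{lin} along particle paths and using \eqref{energy}, we get \eqref{goal}.

\step{4} \emph{The case of bounded $\lambda_n$.} Now $\tau_n(1)\to\infty$. By \eqref{m}, $m\to1$ on every part of the path where $\tau_n(1)-\tau_n(t)$ is bounded. It follows from $D_t\G=-m\G|\G|$ that the solutions are defined on any given $[t_0,1]\subset(0,1]$ for large $n$. On that interval,
\[
\G_n\to1/t,\qquad\sigma_n\to-4/t,\qquad\limsup b_n\le t^{-1/2}.
\]
The coefficients of $v_n$ and $p_n$ are uniformly bounded and uniformly Lipschitz in $t$. They converge to those of polynomials $v^0,p^0$ with
\[
\nabla v^0=\operatorname{diag}(1/t,-1/t),\qquad\nabla^2p^0=\operatorname{diag}(0,-2/t^2),\qquad(\p_t+v^0\cdot\nabla)p^0=-4p^0/t .
\]
Since $h(0,1)=1$, a time dependent translation turns this flow into one of the models \eqref{models}.

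The domain $\Om^0(t)$ is convex, its length scale is bounded below, and $\nabla p^0\ne0$ on its boundary. Also $p-p_n\to0$ in $C^8$ on every $B_R(\zeta_n(t))$. Continuing along straight segments, we see that the part of $\Om(t)$ at bounded $d$-distance from $\zeta_n(t)$ converges locally in $C^8$ to $\Om^0(t)$.

By \eqref{bdd} and \eqref{lin}, $u$ and $f$ converge locally uniformly in space and time. The functions $g$ and $\Pi_n$ converge weak-$*$ in time. The limit of $g$ vanishes on the boundary, since $g$ is uniformly Lipschitz in space. Write the limit of $u$ as $\nabla\phi$, with $\phi$ harmonic and zero on the limiting particle path. The first equation in \eqref{lin} becomes $D_t\phi+f=0$.

On each $B_R(\zeta_n(t))$ we have $\omega(\tau)/\omega(\tau_n(t))\to1$, because $\Lambda_n\delta_n\to0$. So the bound on $\Nn_8$ gives \eqref{growth} on all of $\Om^0(t)$. By Lemma \ref{l:liou}, $u\to0$ and $f\to0$.

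It follows that $(\sigma-\sigma_n)/\kappa_n\to0$ locally. Hence, for fixed $t$, any limit of $g$ is harmonic, and by \eqref{barrier} it is bounded by a multiple of $p^0$. In the variable $w$ it is a harmonic function on a strip, of polynomial growth and zero on the boundary. So it vanishes. Interpolating with \eqref{bdd} gives $\ell_n(t)\to0$ for each $t$, boundedly on $[t_0,1]$.

Apply \eqref{ell} on $B_{R_0}(\zeta_n(t_0))$ and restore the units. With a constant independent of $t_0$,
\[
E_n(t_0)\lesssim b_n^2\,|\G_n|^{4N+2}\,h(\zeta_n)^4\big|_{t=t_0}.
\]
By \eqref{h}, $h(\zeta_n(t_0))\lesssim t_0^{-3}$ for large $n$, so $\limsup E_n(t_0)\lesssim t_0^{-4N-15}$. Now \eqref{energy} yields
\[
\limsup E_n(1)\lesssim t_0^{8N-2}\,t_0^{-4N-15}=t_0^{23}.
\]
Letting $t_0\to0$ proves \eqref{goal}.

\step{5} \emph{Conclusion.} We work at $t=1$. By \eqref{goal}, \eqref{bdd} and interpolation, $u\to0$ in $H^{N-1/4}$ and $f\to0$ in $H^N$ on every $B_R(0)$. To show that $X(0,1)/\kappa_n\to0$, it remains to treat $\nabla^Nu$ in $L^2(\Om)$ and $\nabla^Nf$ in $L^2(\p\Om)$.

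Regard $T$ as a complex number. As $\bar u$ is holomorphic, $|\D u|=|T|^N|\p_z^N\bar u|$. Near the boundary $|T|$ is bounded below, and away from it interior estimates apply. So $\nabla^Nu\to0$ in $L^2(B_1(0))$.

Next, $f_{z\bar z}=-(|\G|^2-|\G_n|^2)/(2\kappa_n)$. Hence the mixed derivatives $\p_z^i\p_{\bar z}^{N-i}f$, $0<i<N$, tend to zero in $L^2(\p\Om)$, and $\p_{\bar z}\p_z^Nf$ is bounded in $L^2(\Om)$. Put $W=T^N\p_z^Nf$. Then $\D f-2\Re W\to0$ in $L^2(\p\Om)$, so $\chi\Re W\to0$ there.

On the positively oriented boundary, $\bar T\,dz=-|\nabla p|\,ds$. By Stokes' theorem,
\[
\int_{\p\Om}\chi^2W^2|\nabla p|\,ds=-2i\int_\Om\p_{\bar z}(\chi^2W^2\bar T)\,dA\to0,
\]
since $W\to0$ and $\p_{\bar z}W$ is bounded in $L^2(\Om)$. Taking real parts gives $\chi\Im W\to0$ in $L^2(\p\Om)$. Thus $\chi\nabla^Nf\to0$ in $L^2(\p\Om)$.

We conclude that $X(0,1)/\kappa_n\to0$. This contradicts $X(0,1)>\kappa_n/2$.
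\end{proof}

\begin{proof}[Proof of Theorem \ref{t:global}]
Let $\delta=\ep^{1/4}$.

\step{1} Suppose first that $S=\emptyset$, and take the maximal smooth solution given by Theorem \ref{t:lwp}. The bounds \eqref{boot} hold strictly at $t=0$. Lemma \ref{l:ode} and Proposition \ref{p:main} improve each of them. While they hold, $D_t|\G|^{-1}=\Re m\in[\frac34,M+1]$, so $\G$ cannot vanish. By continuity, \eqref{boot} holds on the whole interval of existence.

The same identity shows that $|\G|$ decreases along particle paths and that $|\G|\approx|\G_0|/\theta$. By \eqref{m} we also have $|\G|\approx|\G_0|e^{-\tau}$, so $e^\tau\approx\theta$. The estimates in (2) now follow from \eqref{boot}, \eqref{m} and \eqref{h}, with $\Nn_8$ in place of $\Nn_7$. Moreover $|q|\lesssim|\G|p$ by \eqref{barrier}, so
\begin{equation}\label{pcomp}
\theta^{-C}p_0\lesssim p\circ\Phi\lesssim\theta^Cp_0 .
\end{equation}
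Since $D_t\arg\G=-|\G|\Im m$, the argument of $\G$ changes by $O(\delta^2)$ along each path. Together with $\Re\G_0\ge0$ and \eqref{hess}, this gives
\begin{equation}\label{concave}
p_{yy}\le-\tfrac12|\G|^2 .
\end{equation}

Suppose the maximal time $t_1$ is finite. On $[0,t_1)$, the functions $h$ and $|\G|$ are bounded above and below. So the Taylor coefficient is bounded below, and $v,p,q,\Phi$ are bounded in $C^8$. Hence $\Phi$ and $p\circ\Phi$ converge in $C^2$ as $t\to t_1$, and the limit of $\Phi$ is an area preserving local diffeomorphism. By \eqref{pcomp}, \eqref{concave} and Lemma \ref{l:inj}, this limit is an embedding. Theorem \ref{t:lwp} then continues the solution, a contradiction. So the solution is global.

\step{2} For general $S$, we cut off the crests along level sets of the pressure. Choose regular values $c_k\downarrow0$ of $p_0$. Let $\Om^k$ be the component of $\{p_0>c_k\}$ containing a fixed point of $\Om_0$. These are smooth domains, compactly contained in $\Om_0$, and they exhaust it.

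The pressure of the data $(\Om^k,v_0)$ is exactly $p_0-c_k$. So $\G$ and $m$ are unchanged, while $h^2$ is replaced by the smaller quantity $h_0^2-c_k|\G_0|^{-2}$. Hence these data are $(M,\ep)$-admissible. Step 1 gives global solutions with flow maps $\Phi^k$ and pressures $p^k$.

Let $K\subset\Ob_0\setminus S$ be compact. For large $k$, the initial values of $h$ and $|\G|$ on $K\cap\Om^k$ are bounded above and below, independently of $k$. The estimates of Step 1 are pointwise along particle paths. So on bounded time intervals, the functions $\Phi^k$, $\Phi^k_t$, $p^k\circ\Phi^k$ and $\p_t(p^k\circ\Phi^k)$ are bounded in $C^8(K\cap\Om^k)$, and $\Phi^k_{tt}$ is bounded in $C^7(K\cap\Om^k)$.

A subsequence converges locally in $\Om_0$. The uniform bounds show that the limit extends in $C^7$ to $\Ob_0\setminus S$. The equations, the estimates in (2), \eqref{pcomp} and \eqref{concave} all pass to the limit. In particular $p\circ\Phi$ is positive in $\Om_0$ and zero on $\p\Om_0\setminus S$.

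\step{3} By (2),
\[
|\Phi_{tt}|=|\nabla p|\circ\Phi\lesssim|\G_0|^2h_0\theta^{-3}.
\]
Integrating twice in time gives (3) off $S$, with $|V-v_0|\lesssim|\G_0|h_0$. Since $(1+|\G_0|^2)h_0\to0$ at $S$, the functions $V$, $\Phi$, $\Phi_t$, $p\circ\Phi$ and $\nabla p\circ\Phi$ extend continuously to $S$. At $a\in S$ their values are
\begin{equation}\label{tip}
V=\Phi_t=v_0(a),\qquad\Phi=a+tv_0(a),\qquad p=0,\qquad\nabla p=0 .
\end{equation}
Lemma \ref{l:inj} now shows that $\Phi(\cdot,t)$ is injective on $\Ob_0$, and gives (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:crest}]
The first two statements are contained in \eqref{tip}. The pressure is positive and superharmonic, and its gradient tends to zero at $z_*(t)$. So Hopf's lemma excludes an interior disc.

We have $\p_t\nabla\Phi=\nabla v\,\nabla\Phi$ and $|\G|\le|\G_0|$. In the operator norm this gives $|\nabla\Phi-I|\le e^{t|\G_0|}-1$, which proves (1).

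For (2), fix $t>0$ and put $\gamma_t=(t+1/\gamma)^{-1}$. Near the crest, $|\G|\approx\gamma_t$. The vertical chords of $\Om(t)$ shrink to $z_*(t)$ as $x\to x_*(t)$. Let $H(x)$ be the maximum of $p$ on the chord above $x$. Then $H'=p_x$ and $H''=\det\nabla^2p/p_{yy}$, evaluated at the maximum point. So $H$ and $H'$ tend to zero at $x_*(t)$. By \eqref{hess}, \eqref{concave} and Theorem \ref{t:global}(2),
\[
\limsup_{x\to x_*(t)}|H''|\lesssim\gamma_t^2(1+\gamma t)^{-1/2}.
\]
Finally, \eqref{concave} gives $y_+-y_-\lesssim\sqrt H/\gamma_t$ near the crest. This proves (2).
\end{proof}

\section{Examples: Angled crests and cusps}\label{s:ex}

If $F$ and $H$ are holomorphic, then $v=\bar F$ and $p=\Re H-\frac12|F|^2$ satisfy $\Delta p=-2|\G|^2$. So we can write down the pressure first and define the domain as the set where it is positive.

Fix $M\ge1$. Let $\ep>0$ be small depending on $M$, let $|\beta|\le\ep$, and put $k=2+2\beta$. In the sector $z=re^{i\vartheta}$, $0<r\le1$, $|\vartheta|\le\pi/4$, define
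\[
\bar v_0=z^{1+\beta},\qquad p_0=\tfrac12\Re\big(\mu(z)z^k\big)-\tfrac12|z|^k ,
\]
where $\mu$ is one of the two functions
\[
\mu(z)=M_0-(M_0-1)z^\ep\quad(1<M_0\le M),\qquad\qquad\mu(z)=1+\ep z(1-z).
\]
In both cases $\dist(\mu,[1,M])\lesssim\ep$, and $|z^j\mu^{(j)}|\lesssim\ep$ for $1\le j\le10$.

The function $G(r,\vartheta)=2r^{-k}p_0=\Re(\mu e^{ik\vartheta})-1$ is even in $\vartheta$. We have $G_\vartheta=-k\mu(r)\sin k\vartheta+O(\ep\vartheta)<0$ for $0<\vartheta\le\pi/4$, and $G(r,\pi/4)<0$. Also $G(r,0)=\mu(r)-1$ is positive for $0<r<1$ and has a simple zero at $r=1$. Hence
\[
\Om_0=\{p_0>0\}=\{0<r<1,\ |\vartheta|<\vartheta_+(r)\}
\]
is a bounded domain which is smooth except at the origin.

Here $\G_0=(1+\beta)z^\beta$, so $\Re\G_0>0$. Direct differentiation gives $h_0\lesssim r$, $m=\mu+O(\ep)$, and
\[
|\nabla^jv_0|\lesssim\ep r^{1+\beta-j}\quad(2\le j\le10),\qquad|\nabla^jp_0|\lesssim\ep r^{k-j}\quad(3\le j\le10).
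\]
So these data form an $(M,C\ep)$-admissible drop with $S=\{0\}$. Theorems \ref{t:global} and \ref{t:crest} apply to them, with $\gamma=0$, $1$ or $\infty$ according as $\beta>0$, $\beta=0$ or $\beta<0$.

\bigskip\noindent\textbf{1. Angled crests}\medskip

For the first choice of $\mu$ we have $\cos(k\vartheta_+(r))\to1/M_0$ and $r\vartheta_+'(r)=O(r^\ep)$ as $r\to0$. So the interface has one-sided tangents at the origin, and it has a corner there of angle
\[
\Theta=\frac{\arccos(1/M_0)}{1+\beta}.
\]
Given $0<\Theta<\pi/2$, take $M=2/\cos\Theta$, then $\ep$ small, and $M_0=1/\cos((1+\beta)\Theta)$. The choice $\beta=\ep$ gives Corollary \ref{c:angles}(1) for this angle. The choice $\beta=-\ep$ gives Corollary \ref{c:angles}(2), since $\sup|\G_0|=\infty$ and $|\G|\approx|\G_0|/(1+t|\G_0|)$.

\bigskip\noindent\textbf{2. Cusps}\medskip

For the second choice of $\mu$ we have $\vartheta_+(r)\approx\sqrt{\ep r}$ and $r\vartheta_+'(r)\to0$ as $r\to0$. So the interface has a cusp at the origin. With $\beta=\ep$, this cusp keeps its tangent for all time. This is the case $\Theta=0$ of Corollary \ref{c:angles}(1), and it completes the proof of the corollary.

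\begin{thebibliography}{99}

\bibitem{Ag20} S. Agrawal, \emph{Rigidity of singularities of 2D gravity water waves}, J. Differential Equations \textbf{268} (2020); arXiv:1807.05458.

\bibitem{Ag23} S. Agrawal, \emph{Uniform in gravity estimates for 2D water waves}, arXiv:2301.04599.

\bibitem{AD} T. Alazard and J.-M. Delort, \emph{Global solutions and asymptotic behavior for two dimensional gravity water waves}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015).

\bibitem{AFT} C. J. Amick, L. E. Fraenkel and J. F. Toland, \emph{On the Stokes conjecture for the wave of extreme form}, Acta Math. \textbf{148} (1982).

\bibitem{CCFGG} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo and J. G\'omez-Serrano, \emph{Finite time singularities for the free boundary incompressible Euler equations}, Ann. of Math. \textbf{178} (2013).

\bibitem{CL} D. Christodoulou and H. Lindblad, \emph{On the motion of the free surface of a liquid}, Comm. Pure Appl. Math. \textbf{53} (2000).

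\bibitem{CEG1} D. C\'ordoba, A. Enciso and N. Grubic, \emph{Local wellposedness for the free boundary incompressible Euler equations with interfaces that exhibit cusps and corners of nonconstant angle}, arXiv:2107.09751.

\bibitem{CEG2} D. C\'ordoba, A. Enciso and N. Grubic, \emph{Finite-time singularity formation for angled-crested water waves}, arXiv:2303.00027.

\bibitem{HJ} M. Had\v zi\'c and J. Jang, \emph{Expanding large global solutions of the equations of compressible fluid mechanics}, Invent. Math. \textbf{214} (2018).

\bibitem{IPTT} M. Ifrim, B. Pineau, D. Tataru and M. A. Taylor, \emph{Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations}, Ann. PDE \textbf{11} (2025); arXiv:2309.05625.

\bibitem{IT} M. Ifrim and D. Tataru, \emph{Two dimensional water waves in holomorphic coordinates II: global solutions}, Bull. Soc. Math. France \textbf{144} (2016).

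\bibitem{IP} A. D. Ionescu and F. Pusateri, \emph{Global solutions for the gravity water waves system in 2d}, Invent. Math. \textbf{199} (2015).

\bibitem{JK} D. Jerison and C. E. Kenig, \emph{The inhomogeneous Dirichlet problem in Lipschitz domains}, J. Funct. Anal. \textbf{130} (1995).

\bibitem{KW} R. H. Kinsey and S. Wu, \emph{A priori estimates for two-dimensional water waves with angled crests}, Camb. J. Math. \textbf{6} (2018).

\bibitem{LP} J.-G. Liu and R. L. Pego, \emph{In search of local singularities in ideal potential flows with free surface}, arXiv:2108.00445.

\bibitem{LH72} M. S. Longuet-Higgins, \emph{A class of exact, time-dependent, free-surface flows}, J. Fluid Mech. \textbf{55} (1972).

\bibitem{LH80} M. S. Longuet-Higgins, \emph{On the forming of sharp corners at a free surface}, Proc. Roy. Soc. London Ser. A \textbf{371} (1980).

\bibitem{Pu} V. V. Pukhnachev, \emph{Small perturbations of plane unsteady motion of an ideal incompressible fluid with a free boundary in the shape of an ellipse}, J. Appl. Mech. Tech. Phys. \textbf{12} (1971), 530--538.

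\bibitem{RSS} J. Roberts, S. Shkoller and T. C. Sideris, \emph{Affine motion of 2d incompressible fluids surrounded by vacuum and flows in $\mathrm{SL}(2,\mathbb R)$}, arXiv:1811.07781.

\bibitem{SS} S. Shkoller and T. C. Sideris, \emph{Global existence of near-affine solutions to the compressible Euler equations}, Arch. Ration. Mech. Anal. \textbf{234} (2019).

\bibitem{Si} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations \textbf{5} (1997).

\bibitem{Wu97} S. Wu, \emph{Well-posedness in Sobolev spaces of the full water wave problem in 2-D}, Invent. Math. \textbf{130} (1997).

\bibitem{Wu12} S. Wu, \emph{On a class of self-similar 2D surface water waves}, arXiv:1206.2208.

\bibitem{Wu19} S. Wu, \emph{Wellposedness of the 2D full water wave equation in a regime that allows for non-$C^1$ interfaces}, Invent. Math. \textbf{217} (2019).

\end{thebibliography}

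\end{document}
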